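\documentclass{lmcs}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\bit}{\mathrm{bit}}

\begin{document}

\title{Bounding the Cost of Complementing Unambiguous Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of states that a non-deterministic automaton needs to recognise the complement of an unambiguous automaton with $n$ states. The published bounds are $n^{\tilde\Omega(\log n)}$ and roughly $2^{n/2}$. We show that for finite languages this cost is neither quasi-polynomial nor exponential. We give a complementation construction with $2^{O(n\log\log n/\log n)}$ states. It remains subexponential for every unambiguous automaton, on words of length up to $2^{n^{o(1)}}$. In the other direction, we show that $2^{n^{1/2-o(1)}}$ states can be necessary, for finite languages, and also over a binary alphabet. We prove that the exponent $1/2$ is exact for the class of automata used in the lower bound. A subexponential construction for words of unbounded length is left open.
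\end{abstract}

\maketitle

\section{Introduction}

Complementing a non-deterministic automaton (NFA) costs as much as determinising it: $2^n$ states are needed in the worst case. Since complementation underlies inclusion testing and most translations from logic to automata, much effort has gone into finding restricted forms of non-determinism for which this blow-up can be avoided.

Kuperberg and Majumdar \cite{KM19} compare two such restrictions. The \emph{width} of an automaton is the number of states one has to follow in order to build an accepting run online. Its \emph{ambiguity} is the number of accepting runs on a word. They show that an automaton of width $k$ can be determinised, hence complemented, through a powerset construction limited to sets of size $k$. They also observe that this does not help for unambiguous automata (UFAs), whose width can be almost maximal. This leaves the question of what unambiguity does to the cost of complementation.

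Colcombet conjectured that this cost is polynomial \cite{Col15}, and Raskin refuted the conjecture \cite{Ras18}. The best published lower bound is $n^{\tilde\Omega(\log n)}$. It was obtained for finite languages by G\"o\"os, Kiefer and Yuan \cite{GKY22}, building on \cite{BBGJK21}. Their method, two-party communication complexity, cannot go beyond $n^{O(\log n)}$, because of a protocol of Yannakakis \cite{Yan91}. On the other side, the upper bound $n\cdot 2^{0.786n}$ of \cite{JJS18} was lowered to $\sqrt{n+1}\cdot2^{n/2}$ by Indzhev and Kiefer \cite{IK22}, who raise the possibility of a subexponential construction. Over a unary alphabet, $n^{O(\log n)}$ states suffice \cite{CDG23}. Closing the gap is described in \cite{GKY22} as one of the foremost challenges on unambiguous automata.
\medskip

We improve both bounds, and show that for finite languages neither has the right order of growth.

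Our first result is that a UFA for a finite language can be complemented with $2^{O(n\log\log n/\log n)}$ states, over any alphabet. To our knowledge, this is the first subexponential construction beyond the unary case. It applies to arbitrary UFAs as long as the input has length at most $2^{n^{o(1)}}$. Therefore an exponential lower bound, if there is one, must use words of length $2^{n^{\Omega(1)}}$.

Our second result is a lower bound of $2^{n^{1/2-o(1)}}$ states. The automata we use are \emph{oblivious}: a letter can stop a run, but it has no influence on where the run goes. Our third result is a matching upper bound $2^{O(\sqrt n\log n)}$ for oblivious UFAs recognising finite languages.

These results do not settle the problem completely. For finite languages, a gap remains between our first two bounds. For words of unbounded length, we do not improve the upper bound of \cite{IK22}. Moreover, our complement automata may be ambiguous, whereas those of \cite{IK22} are not.
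\medskip

We borrow several ideas. The cliques of Section~\ref{sec:upper} come from \cite{Yan91,IK22}, and the bisection of the input is inspired by monotonicity testing \cite{EKKRV00}. The lower bound repeatedly simplifies a description while counting the errors made, in the manner of Razborov's approximation method \cite{Raz85}. It uses a density increment of a kind that is common in communication complexity, see for instance \cite{GLMWZ16}. The deletion step of Section~\ref{sec:obl} follows the principle of the protocol from \cite{Yan91}.
\medskip

Section~\ref{sec:def} fixes notations. The subexponential construction is described in Section~\ref{sec:upper}, and the lower bound is proved in Section~\ref{sec:lower}. We return to oblivious automata in Section~\ref{sec:obl}.

\section{Definitions}\label{sec:def}

We write $[i,j]$ for $\{i,i+1,\dots,j\}$. Logarithms are in base $2$, except for $\ln$. The letters of a word $w$ of length $\ell$ are read at \emph{times} $0,\dots,\ell-1$. We write $w_t$ for the letter read at time $t$, and $w[t,t')$ for $w_t\dots w_{t'-1}$.

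\subsection{Automata}

An NFA is a tuple $\A=(Q,\Sigma,I,\Delta,F)$, with $I,F\subseteq Q$ and $\Delta\colon Q\times\Sigma\to2^Q$. Requiring a single initial state would cost one more state. The alphabet is finite, and may depend on the automaton unless stated otherwise. For $X\subseteq Q$ and a word $w$, $\Delta(X,w)$ is the set of states reached from $X$ by reading $w$, and
$$\Delta^{-1}(X,w)=\{p\in Q\mid \Delta(p,w)\cap X\neq\emptyset\}.$$

The automaton $\A$ is a \emph{UFA} if every word has at most one accepting run. It is \emph{trim} if every state occurs in an accepting run. Trimming preserves the language and unambiguity. If $\A$ has $n$ states and $L(\A)$ is finite, then all accepted words have length less than $n$.

We say that $\A$ is \emph{oblivious} if for every state $p$, the set $\bigcup_{a\in\Sigma}\Delta(p,a)$ has at most one element.

\subsection{Probabilities}

We use the following form of the Chernoff bound \cite[Theorem 4.4]{MU05}. If $Z$ is a sum of independent $\{0,1\}$-valued random variables and $z\geq6\,\mathbb E[Z]$, then $\Pr[Z\geq z]\leq2^{-z}$.

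\section{A subexponential complementation}\label{sec:upper}

This section is devoted to the following theorem.

\begin{thm}\label{thm:upper}
Let $n,N\geq4$, and let $\A$ be a UFA with $n$ states. There is an NFA with
$$2^{O(n\log\log(nN)/\log n)}$$
states that accepts no word of $L(\A)$, and accepts all other words of length at most $N$.
\end{thm}

\begin{cor}\label{cor:finite}
If a finite language is recognised by a UFA with $n$ states, its complement is recognised by an NFA with $2^{O(n\log\log n/\log n)}$ states.
\end{cor}
\begin{proof}
Take $N=n$, and add $n+1$ states to accept all words of length at least $n$.
\end{proof}

\begin{rem}
Unambiguity is needed here. There is an acyclic NFA with $O(m)$ states whose accepted words of length $2m$ are the binary words not of the form $vv$: it guesses two different letters at distance $m$. By the usual fooling set argument, its complement requires $2^m$ states.
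\end{rem}

We fix a trim UFA $\A=(Q,\Sigma,I,\Delta,F)$ with at most $n$ states.

\subsection{Partial powerset construction}

Let $\Ss$ be a family of subsets of $Q$. We define an NFA $\A_\Ss$ with set of states $\Ss$ as follows:
\begin{itemize}
\item $S$ is initial if $I\subseteq S$, and accepting if $S\cap F=\emptyset$;
\item there is a transition from $S$ to $S'$ on the letter $a$ if $\Delta(S,a)\subseteq S'$.
\end{itemize}
A run of $\A_\Ss$ on $w$ ends in a superset of $\Delta(I,w)$, so $\A_\Ss$ accepts no word of $L(\A)$. Our task is to find a small family $\Ss$ that gives an accepting run to all other short words. Its members will be close to one fixed set of states.

\subsection{Cliques}

A set $C\subseteq Q$ is a \emph{clique} if for all $p,p'\in C$, there is a word $v$ with $p,p'\in\Delta(I,v)$. The set $I$ is a clique, and so is every singleton. Subsets of cliques are cliques, and if $C$ is a clique then so is $\Delta(C,w)$, for any word $w$.

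\begin{lem}\label{lem:cross}
Let $X$ be a union of at most $h$ cliques, and let $Y$ be a set containing no clique of size greater than $b$. For every word $w$, we have
$$|\Delta(X,w)\cap Y|\leq hb,\qquad |X\cap\Delta^{-1}(Y,w)|\leq hb,\qquad |X\cap\Delta^{-1}(F,w)|\leq h.$$
\end{lem}
\begin{proof}
It suffices to treat the case where $X$ is one clique. The set $\Delta(X,w)\cap Y$ is then a clique included in $Y$, which gives the first inequality.

Let $p,p'\in X$ be distinct, and let $v$ be a word reaching both. They cannot both be in $\Delta^{-1}(F,w)$, since $vw$ would have two accepting runs. This gives the third inequality.

The sets $\Delta(p,w)$ and $\Delta(p',w)$ are also disjoint. Indeed, a common state would accept some word $w'$, as $\A$ is trim, and $vww'$ would have two accepting runs. So $X\cap\Delta^{-1}(Y,w)$ injects into $\Delta(X,w)\cap Y$, which gives the second inequality.
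\end{proof}

We now sort the states according to the size of the cliques they belong to. A word can move only few states down this order by a large amount.

\begin{lem}\label{lem:gap}
Let $K\geq2$ be an integer with $K^2\leq n$. There are sets $X\subseteq M\subseteq Q$ and $Y\subseteq Q\setminus M$ such that
\begin{enumerate}
\item $|Q\setminus(X\cup Y)|\leq 4n\log K/\log n$;
\item for every word $w$, each of the following sets has at most $n/K$ elements:
$$\Delta(M,w)\cap Y,\quad \Delta(I,w)\cap Y,\quad X\cap\Delta^{-1}(Q\setminus M,w),\quad X\cap\Delta^{-1}(F,w).$$
\end{enumerate}
\end{lem}
\begin{proof}
We partition $Q$ by repeatedly removing a largest clique from the remaining states. The sizes of the parts are non-increasing. For $x\geq1$, let $Q_x$ be the union of the parts of size at least $x$. Then $Q_x$ is a union of at most $n/x$ cliques, and $Q\setminus Q_x$ contains no clique of size $x$ or more.

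Let $g=\lfloor\log n/(2\log K)\rfloor$. We have $g\geq1$, hence $g\geq\log n/(4\log K)$. The sets $Q_{K^{2j}}\setminus Q_{K^{2j+2}}$ for $j\in[0,g-1]$ are pairwise disjoint, so one of them has at most $n/g$ elements. For this $j$, we set
$$b=K^{2j},\qquad X=Q_{K^2b},\qquad M=Q_{Kb},\qquad Y=Q\setminus Q_b.$$
The first item holds by the choice of $j$. By Lemma~\ref{lem:cross}, the four sets of the second item have sizes at most
$$\frac n{Kb}\cdot b,\qquad b,\qquad \frac n{K^2b}\cdot Kb,\qquad \frac n{K^2b}$$
respectively. Since $K^2b\leq n$, all these numbers are at most $n/K$.
\end{proof}

\subsection{Building a run by bisection}

One could try to build a run from left to right, by applying $\Delta$ and adding $M$ at each step. But each step could then bring $n/K$ new states into $Y$, and these states would accumulate. We avoid this by choosing the sets in a different order, so that each of them depends on only logarithmically many others.

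\begin{lem}\label{lem:bisect}
Let $K,X,M,Y$ be as in Lemma~\ref{lem:gap}, and let $e=(\lceil\log N\rceil+3)\,n/K$. Let $\Ss$ be the family of sets $S\subseteq Q$ with $|S\cap Y|\leq e$ and $|X\setminus S|\leq e$. Then $\A_\Ss$ accepts every word $w\notin L(\A)$ of length at most $N$.
\end{lem}
\begin{proof}
Let $\ell=|w|$. We build a run $S_0,\dots,S_\ell$ in rounds. In round $0$, we set
$$S_0=(I\cup M)\setminus\Delta^{-1}(F,w),\qquad S_\ell=(\Delta(S_0,w)\cup M)\setminus F.$$
These two definitions agree if $\ell=0$. Since $w\notin L(\A)$, we have $I\subseteq S_0$. We also have $S_\ell\cap F=\emptyset$. Finally, no state of $S_0$ accepts $w$, so $\Delta(S_0,w)\subseteq S_\ell$.

We maintain the property that $\Delta(S_l,w[l,r))\subseteq S_r$ whenever $l<r$ are consecutive among the indices treated so far. In each new round, for every such pair with $r-l\geq2$, we take $t=\lfloor(l+r)/2\rfloor$ and set
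$$S_t=\big(\Delta(S_l,w[l,t))\cup M\big)\setminus\Delta^{-1}\big(Q\setminus S_r,\,w[t,r)\big).$$
By construction, $\Delta(S_t,w[t,r))\subseteq S_r$. By the property for the pair $(l,r)$, no state of $\Delta(S_l,w[l,t))$ is removed, so this set is included in $S_t$. The property is therefore preserved. After round $\lceil\log N\rceil$ all indices have been treated, and $\Delta(S_t,w_t)\subseteq S_{t+1}$ for all $t<\ell$.

It remains to show that the sets $S_t$ belong to $\Ss$. We claim that if $S_t$ is defined in round $j$, then:
\begin{itemize}
\item $S_t$ is covered by $\Delta(I,w[0,t))$ and at most $j+2$ sets $\Delta(M,w[t',t))$ with $t'\leq t$;
\item $Q\setminus S_t$ is covered by $\Delta^{-1}(F,w[t,\ell))$ and at most $j+2$ sets $\Delta^{-1}(Q\setminus M,w[t,t'))$ with $t'\geq t$.
\end{itemize}
For $j=0$, this is read off the definitions of $S_0$ and $S_\ell$. For later rounds, we use the inclusions
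$$S_t\subseteq M\cup\Delta(S_l,w[l,t)),\qquad Q\setminus S_t\subseteq(Q\setminus M)\cup\Delta^{-1}(Q\setminus S_r,w[t,r)).$$
The operators $\Delta$ and $\Delta^{-1}$ distribute over unions. So the covers of $S_l$ and of $Q\setminus S_r$ yield covers of $S_t$ and of $Q\setminus S_t$ with one more set each, corresponding to $t'=t$. This proves the claim.

By Lemma~\ref{lem:gap}, each set of the first cover has at most $n/K$ elements in $Y$, and each set of the second has at most $n/K$ elements in $X$. Hence $|S_t\cap Y|\leq e$ and $|X\setminus S_t|\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $K=(\lceil\log N\rceil+3)\lceil\log n\rceil^2$, so that $\log K=O(\log\log(nN))$. If $K^2>n$, then $n\leq2n\log K/\log n$, and the full powerset construction is within the required bound.

Otherwise, we take the family $\Ss$ of Lemma~\ref{lem:bisect}, for which $e\leq n/\log^2n$. A set $S\in\Ss$ is determined by $S\cap Y$, by $X\setminus S$, and by its intersection with $Q\setminus(X\cup Y)$. Therefore
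$$\log|\Ss|\leq2e\log(n+1)+\frac{4n\log K}{\log n}=O\Big(\frac{n\log\log(nN)}{\log n}\Big).\qedhere$$
\end{proof}

\section{A lower bound on the size of the complement}\label{sec:lower}

We now show that no construction can be quasi-polynomial.

\begin{thm}\label{thm:lower}
For every $\varepsilon>0$ and every large enough $n$, there is an oblivious UFA with at most $n$ states, recognising a finite language, such that every NFA for the complement has at least $2^{n^{1/2-\varepsilon}}$ states.
\end{thm}

\subsection{Intuitive account of the construction}

A letter consists of $q$ bits. The automaton starts about $q^2$ runs, called tokens, which advance along fixed lanes. At each step a token tests one bit of the current letter, and it is killed if this bit has the wrong value. The tests are chosen at random. After a little more than $q$ steps, any two tokens have tested a common bit for opposite values, which makes the automaton unambiguous. About $q$ tokens follow one another on each lane, so that about $q^2$ states are enough.

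An NFA for the complement has to certify that all tokens are killed. The tokens it certifies during an interval of time are determined by the two states visited at the ends of this interval. If the NFA is small, this set carries little information on the input. We show that it is then killed, up to a small error, by just a few input bits. This passes from short intervals to longer ones. For the whole word it is absurd, because a few bits kill only a small fraction of the tokens.

\subsection{The automaton $\A$}

We fix an integer $d\geq4$, and let $B$ be a large even integer. All asymptotic notations in this section refer to $B\to\infty$ with $d$ fixed. We set
$$q=B^d,\qquad N=qB,\qquad L=N/2,\qquad u=q/B,\qquad k=7d.$$

The alphabet is $\{0,1\}^q$, and the set of states is $[1,q]\times[0,3L-1]$. Each state $p$ has labels $\col(p)\in[1,q]$ and $\bit(p)\in\{0,1\}$, to be chosen below. For $y<3L-1$, the state $p=(i,y)$ has a transition to $(i,y+1)$ on the letters whose coordinate $\col(p)$ equals $\bit(p)$. There are no other transitions. The state $(i,y)$ is initial if $y<L$, and accepting if $y\geq2L$. The automaton $\A$ is oblivious and acyclic, and has $\frac32B^{2d+1}$ states.

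We call the $m=qL$ initial states \emph{tokens}. We identify a word $x$ of length $N$ with a valuation of the set of \emph{variables} $V=[0,N-1]\times[1,q]$. At time $t$, the token $(i,h)$ \emph{tests} the variable $(t,\col(i,h+t))$, and expects the value $\bit(i,h+t)$. This variable \emph{kills} the token in $x$ if it has the other value. Thus $x$ is rejected if and only if every token is killed.

\begin{lem}\label{lem:labels}
For $B$ large enough, the labels can be chosen so that:
\begin{enumerate}
\item any two distinct tokens test a common variable at some time $t<L$, and expect opposite values for it;
\item every variable is tested by at most $18L$ tokens;
\item for every interval $J\subseteq[0,N-1]$ and every $U\subseteq J\times[1,q]$ with $|U|\leq u$, at most $|J|u$ tokens test more than $k$ variables of $U$.
\end{enumerate}
\end{lem}
\begin{proof}
We choose all labels uniformly and independently, and show that each item fails with probability $o(1)$.

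(1) Consider distinct tokens $(i,h)$ and $(i',h')$ with $h\leq h'$. At time $t$, the second token is in a state that differs from the current state of the first, and that neither token has visited earlier. So whatever happened before, they test the same variable for opposite values with probability $1/(2q)$. The item fails with probability at most $m^2\exp(-L/(2q))=m^2\exp(-B/4)$.

(2) At a given time, distinct tokens are in distinct states. The number of states with a given value of $\col$ has mean $3L$. By the Chernoff bound, the item fails with probability at most $q2^{-18L}$.

(3) Fix $J$, $U$ and a residue $\rho$ modulo $|J|$. Call a token \emph{rich} if it tests more than $k$ variables of $U$. Tests made by one token at different times are independent. So a token is rich with probability at most $(u/q)^{k+1}\leq q^{-7}$.

The tokens $(i,h)$ with $h\equiv\rho\pmod{|J|}$ visit pairwise disjoint sets of states during $J$, so they are rich independently of each other. The probability that at least $u$ of them are rich is at most $m^uq^{-7u}\leq q^{-4u}$.

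There are at most $(|V|+1)^u\leq q^{3u}$ choices for $U$, and at most $N^3\leq q^6$ choices for $J$ and $\rho$. So, except with probability $q^{6-u}$, each of the $|J|$ residue classes contains fewer than $u$ rich tokens, for all $J$ and $U$.
\end{proof}

We fix such labels. Every accepting run has length greater than $L$, so the first item implies that $\A$ is unambiguous.

\subsection{Explaining a set of tokens}

\begin{defi}
Let $x$ be a word of length $N$ and $J\subseteq[0,N-1]$ an interval. A set $T$ of tokens is \emph{$(r,e)$-explained by $x$ in $J$} if there is a set $U\subseteq J\times[1,q]$ of at most $r$ variables such that all but at most $e$ tokens of $T$ are killed in $x$ by a variable of $U$.
\end{defi}

We will use the parameters
$$s=3B^{d-3},\qquad r=k2^{k+1}s,\qquad K=\big\lceil2^{k+1}\big(k\ln(2|V|+1)+1\big)\big\rceil.$$
We have $K=O(\log B)$, so $KBr\leq u$ when $B$ is large.

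The next lemma is the main step. If $T$ is fixed before the word is drawn, an explanation of $T$ can almost always be shortened by a factor $B$, while its error grows only by a factor $K$ and an additive term.

\begin{lem}\label{lem:compress}
Fix $J$, $T$ and $e\geq0$, and let $x$ be uniformly random. The probability that $T$ is $(Br,e)$-explained but not $(r,Ke+|J|u)$-explained by $x$ in $J$ is at most $2^{-s}$.
\end{lem}
\begin{proof}
This event depends only on the variables of $J\times[1,q]$. We view it as a set $E$ of valuations of these variables, and assume for contradiction that $E$ has density greater than $2^{-s}$.

We first fix some variables so that the others are well spread. Start with $W=\emptyset$ and $E'=E$. Suppose that some valuation of $j$ variables outside $W$, with $1\leq j\leq k$, has frequency less than $2^{-j-1}$ in $E'$. Then another valuation of the same variables has frequency at least
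$$\frac{1-2^{-j-1}}{2^j-1}\geq2^{-j}(1+2^{-k-1}).$$
We add these variables to $W$, and keep only the elements of $E'$ that agree with this second valuation. This multiplies the density of $E'$, within the subcube fixed by $W$, by at least $1+2^{-k-1}\geq2^{1/2^{k+1}}$. So the process stops after at most $2^{k+1}s$ steps, with $|W|\leq r$.

At this point, all elements of $E'$ agree on $W$, and every valuation of at most $k$ variables outside $W$ has frequency at least $2^{-k-1}$ in $E'$. There are at most $(2|V|+1)^k$ such valuations. Among $K$ independent uniform elements of $E'$, a given one fails to appear with probability at most $\exp(-K2^{-k-1})$. By the choice of $K$, there exist $x^1,\dots,x^K\in E'$ in which they all appear.

For each $i$, let $U^i$ be a set of at most $Br$ variables that kills, in $x^i$, all but at most $e$ tokens of $T$. Let $U$ be the union of the sets $U^i$, so that $|U|\leq KBr\leq u$. Let $T'$ be the set of tokens of $T$ that are not killed by the common values on $W$.

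Consider a token of $T'$ that tests at most $k$ variables of $U$. Some $x^i$ gives the expected value to all the variables it tests in $U\setminus W$. The same holds on $W$, by definition of $T'$. So this token is one of the at most $e$ tokens of $T$ that $U^i$ does not kill in $x^i$. There are therefore at most $Ke$ such tokens, and Lemma~\ref{lem:labels}(3) bounds the number of the others. We obtain
$$|T'|\leq Ke+|J|u.$$
Hence $W$ witnesses that $T$ is $(r,Ke+|J|u)$-explained by $x^1$ in $J$. This contradicts $x^1\in E$.
\end{proof}

\subsection{Proof of the lower bound}

\begin{lem}\label{lem:lower}
Let $B$ be large enough. If an NFA $\B$ accepts, among the words of length $N$, exactly those rejected by $\A$, then $\B$ has more than $2^{B^{d-3}}$ states.
\end{lem}
\begin{proof}
Assume that $\B$ has at most $2^{B^{d-3}}$ states. For a state $p$ of $\B$ and $t\in[0,N]$, let $D(t,p)$ be the set of tokens that are killed by \emph{every} word of length $t$ leading from an initial state of $\B$ to $p$.

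For $j\in[0,d+1]$, a \emph{block of level $j$} is an interval $[t,t+B^j-1]\subseteq[0,N-1]$ with $t$ a multiple of $B^j$. A \emph{window} is such a block $J$ together with two states $p,p'$ of $\B$. Its set of tokens is
$$T=D(t+B^j,p')\setminus D(t,p).$$
There are at most $2N\cdot2^{2B^{d-3}}\leq2^{s-2}$ windows. We define
$$e_0=0,\qquad e_j=KBe_{j-1}+B^ju\quad\text{for }j\geq1,$$
so that $e_j\leq(K+1)^jB^ju$. A window of level $j$ is \emph{bad} for $x$ if $T$ is not $(r,e_j)$-explained by $x$ in $J$, although
\begin{itemize}
\item for $j=0$, all tokens of $T$ are killed by the letter $x_t$;
\item for $j\geq1$, $T$ is $(Br,Be_{j-1})$-explained by $x$ in $J$.
\end{itemize}

A given window is bad for a random $x$ with probability at most $2^{-s}$. For $j\geq1$, this is Lemma~\ref{lem:compress}. For $j=0$, let $U$ be the set of variables tested at time $t$ by the tokens of $T$. If $|U|\leq r$, the window is never bad. Otherwise, killing all of $T$ prescribes the values of more than $r\geq s$ variables.

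So some window is bad with probability at most $1/4$. Moreover, $\A$ accepts a random word of length $N$ with probability at most $m2^{-N}=o(1)$. We can therefore fix a word $x$ of length $N$, rejected by $\A$, for which no window is bad. Let $p_0,\dots,p_N$ be an accepting run of $\B$ on $x$, and let $D_t=D(t,p_t)$. These sets have three properties.
\begin{itemize}
\item $D_0$ is empty, since the empty word leads to $p_0$.
\item $D_N$ contains all tokens, since every word of length $N$ leading to $p_N$ is rejected by $\A$.
\item Every token of $D_{t+1}\setminus D_t$ is killed by $x_t$. Indeed, it survives some word $v$ of length $t$ leading to $p_t$, and it does not survive $vx_t$, which leads to $p_{t+1}$.
\end{itemize}

For a block $J=[t,t+B^j-1]$, let $T_J=D_{t+B^j}\setminus D_t$. We show by induction on $j$ that $T_J$ is $(r,e_j)$-explained by $x$ in $J$. For $j=0$, this follows from the third property, because no window is bad. For $j\geq1$, the block $J$ consists of $B$ blocks $J_1,\dots,J_B$ of level $j-1$, and $T_J\subseteq T_{J_1}\cup\dots\cup T_{J_B}$. The union of their explanations shows that $T_J$ is $(Br,Be_{j-1})$-explained in $J$. As no window is bad, $T_J$ is $(r,e_j)$-explained in $J$.

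For $J=[0,N-1]$, the set $T_J$ contains all $qL$ tokens. By Lemma~\ref{lem:labels}(2), $r$ variables kill at most $18Lr$ tokens. We obtain $qL\leq18Lr+e_{d+1}$, and therefore
$$q\leq18r+2(K+1)^{d+1}\,\frac qB.$$
Since $r=O(q/B^3)$ and $K=O(\log B)$, the right-hand side is $o(q)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $d$ such that $(d-3)/(2d+1)>1/2-\varepsilon$. Let $B$ be the largest even integer with $\frac32B^{2d+1}\leq n$. For $n$ large enough we have $B^{d-3}\geq n^{1/2-\varepsilon}$, and Lemma~\ref{lem:lower} applies.
\end{proof}

\subsection{Binary alphabet}

The alphabet of $\A$ is large, but each state looks at a single coordinate of the letter. This allows a cheap encoding, at the price of introducing cycles.

\begin{cor}\label{cor:binary}
For every $\varepsilon>0$ and every large enough $n$, there is a UFA over $\{0,1\}$ with at most $n$ states whose complement requires NFAs with at least $2^{n^{1/2-\varepsilon}}$ states. This already holds for NFAs that are only required to be correct on words of length $O(n)$.
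\end{cor}
\begin{proof}
We first use the alphabet $([1,q]\times\{0,1\})\cup\{\#\}$, and encode the letter $(b_1,\dots,b_q)$ as $(1,b_1)\dots(q,b_q)\#$. To each state $p=(i,y)$ of $\A$ we add a copy $p'$, which is neither initial nor accepting. The transitions are as follows:
\begin{itemize}
\item $p$ loops on the letters $(a,b)$ with $a\neq\col(p)$, and moves to $p'$ on $(\col(p),\bit(p))$;
\item $p'$ loops on all letters $(a,b)$, and moves to $(i,y+1)$ on $\#$ if this state exists.
\end{itemize}
These transitions are deterministic, and simulate $\A$ on encoded words.

The new automaton is unambiguous on all words. Indeed, an accepting run reads more than $L$ factors ending with $\#$. By Lemma~\ref{lem:labels}(1), for any two initial states, there is one of the first $L$ factors in which both runs wait for the first letter $(a,b)$ with the same $a$, and require opposite values of $b$.

We now replace the letters by binary words of a common length $O(\log q)$, and let unused binary words act as loops. Each state treats all letters alike, with at most three exceptions. So it can read one binary word deterministically with $O(\log q)$ auxiliary states. The resulting UFA has $O(B^{2d+1}\log B)$ states, and the words of length $N$ have encodings of length $O(B^{2d+1}\log B)$.

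An NFA for the complement gives, by reading encoded letters, an NFA with the same states to which Lemma~\ref{lem:lower} applies. We choose $d$ and $B$ as in the proof of Theorem~\ref{thm:lower}. The logarithmic factor is absorbed by the strict inequality defining $d$.
\end{proof}

\section{Oblivious automata}\label{sec:obl}

We show that the exponent in Theorem~\ref{thm:lower} cannot be improved.

\begin{thm}\label{thm:obl}
If a finite language is recognised by an oblivious UFA with $n$ states, its complement is recognised by an NFA with $2^{O(\sqrt n\log n)}$ states.
\end{thm}
\begin{proof}
Words of length at least $n$ and the empty word are handled by a counter. We treat each length $N\in[1,n-1]$ separately, and take the union of the resulting NFAs.

A \emph{token} is now an initial state whose unique path of length $N$ exists and ends in an accepting state. At time $t$, the token $j$ can read a set of letters $\Sigma_{j,t}$. By unambiguity, for distinct tokens $i,j$ there is a time $c(i,j)=c(j,i)$ at which their sets of letters are disjoint. Given a word $w$, we say that $j$ \emph{survives} an interval $J$ if $w_t\in\Sigma_{j,t}$ for all $t\in J$. We have to certify that no token survives $[0,N-1]$.

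Let $w$ be a rejected word, and let $R$ initially be the set of all tokens. Suppose that some token $i$ survives an interval $J$, and that more than $\sqrt n$ tokens $j\in R\setminus\{i\}$ satisfy $c(i,j)\in J$. Each of these tokens $j$ is killed at time $c(i,j)$. We delete them from $R$, and record the pair $(i,J)$. We repeat this as long as possible, which is at most $\sqrt n$ times. The list of recorded pairs determines the final set $R$.

A \emph{schedule} assigns a time $t_j$ to each $j\in R$. The token $j$ is \emph{pending} at time $t$ if $t_j\leq t$ and $j$ survives $[t_j,t]$. The schedule is \emph{good} for $w$ if at most $12\sqrt n$ tokens are pending at each time. If $|R|\leq1$, any schedule is good.

Otherwise, we draw for each $j\in R$, independently, a uniform token $i\in R\setminus\{j\}$, and set $t_j=c(i,j)$. Fix $t$ and $j$. The times $t'\leq t$ such that $j$ survives $[t',t]$ form an interval, possibly empty, which $j$ survives. Since no further deletion is possible, $j$ is pending at time $t$ with probability at most $\sqrt n/(|R|-1)$. So the expected number of pending tokens is at most $2\sqrt n$. By the Chernoff bound, the schedule is good with probability at least $1-n2^{-12\sqrt n}\geq1/2$.

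Whether a schedule is good depends on $w$ only through the set of pairs $(j,t)$ with $w_t\in\Sigma_{j,t}$, for which there are at most $2^{n^2}$ possibilities. By a union bound, we can fix for each $R$ a list of $n^2+1$ schedules that contains a good one for every word leading to $R$.

The NFA guesses the recorded pairs, a schedule from the list of $R$, and a set $P$ of at most $12\sqrt n$ tokens. It keeps track of the time, and checks that:
\begin{itemize}
\item for each recorded pair $(i,J)$, the token $i$ survives $J$;
\item the set of pending tokens, which it maintains, never has more than $12\sqrt n$ elements, and is included in $P$ at time $N-1$;
\item every token of $P$ is killed at some time.
\end{itemize}
If these checks succeed, every token is killed. Conversely, a rejected word passes them with a good schedule, taking for $P$ the tokens pending at time $N-1$. A state of this NFA is described by $O(\sqrt n\log n)$ bits.
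\end{proof}

\noindent Together with Theorem~\ref{thm:lower}, this gives:

\begin{cor}
The worst-case cost of complementing an oblivious UFA with $n$ states that recognises a finite language is $2^{n^{1/2+o(1)}}$.
\end{cor}

\section{Conclusion}

Bounded width makes complementation polynomial, whereas unambiguity has an intermediate effect. For finite languages, the cost lies between $2^{n^{1/2-o(1)}}$ and $2^{O(n\log\log n/\log n)}$. The lower bound holds a fortiori for general UFAs, and for unambiguous complements.

We conjecture that $2^{n^{1/2+o(1)}}$ states suffice for all UFAs. Two obstacles stand between our proofs and this statement. First, the construction of Section~\ref{sec:upper} stores an arbitrary subset of the states outside $X\cup Y$. The finer method of Section~\ref{sec:obl} relies on knowing where a run would have gone had it not been killed, which has no meaning for general automata. Second, the bisection adds errors at each of its $\log N$ rounds, and gives no saving on words of exponential length. Whether a subexponential complement can be made unambiguous is also open.

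\end{document}
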